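\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{teor}{Theorem}[section]
\newtheorem{prop}[teor]{Proposition}
\newtheorem{lem}[teor]{Lemma}
\newtheorem*{teoA}{Theorem 1}
\numberwithin{equation}{section}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Gys}{Gys}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\OO}{\mathcal O}
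\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\bV}{\mathbf V}
\newcommand{\bT}{\mathbf T}
\newcommand{\sT}{\mathsf T}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\fn}{\mathfrak n}

\begin{document}

\title[Hirzebruch--Zagier classes and anticyclotomic twists]{Hirzebruch--Zagier classes and anticyclotomic twists\\ of Hilbert modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Magrone proved the rank 0 case of the Bloch--Kato conjecture for anticyclotomic twists of elliptic newforms in a quaternionic setting, at primes that are good, ordinary and split. We prove it for Hilbert newforms twisted by anticyclotomic characters of arbitrary infinity type, at every prime $p$ and with no hypothesis on conductors or Galois images. The only cases left open have a base field of odd degree and satisfy both a restriction on local types and a congruence modulo $2$. The proof replaces Heegner cycles by Shimura curves mapping to a fixed Shimura surface, whose cohomology contains the character.
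\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a totally real field and let $f$ be a Hilbert newform over $F$ with trivial central character and even weights $k_\sigma\geq2$, indexed by the real places $\sigma$. Write $\pi$ for the associated representation of $\PGL_2(\A_F)$ and $a_v$ for the eigenvalue on $\pi$ of the Hecke operator $T_v$. A prime $p$ and an isomorphism $\iota:\C\cong\overline\Q_p$ determine a two-dimensional representation $V$ of $G_F$. We normalize it so that an arithmetic Frobenius at a good place $v$ of norm $q_v$ has characteristic polynomial $X^2-a_vX+q_v$. For $F=\Q$ this is $V_f(k/2)$.

Let $K/F$ be a CM extension and let $\chi$ be an anticyclotomic character of $K$, that is, a character of $\A_K^\times/K^\times\A_F^\times$. Then $\chi_\sigma(z)=(z/\bar z)^{j_\sigma}$ with $j_\sigma\in\Z$, and we put
\[
\Sigma(\chi)=\{\sigma:|j_\sigma|\geq k_\sigma/2\},\qquad V_{f,\chi}=V|_{G_K}\otimes\chi,\qquad L(f,\chi)=L(\tfrac12,\pi_K\otimes\chi).
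\]
For the Selmer group $\Sel=H^1_f$ of \cite{BK}, the Bloch--Kato conjecture predicts
\begin{equation}\label{BK}
L(f,\chi)\neq0\ \Longrightarrow\ \Sel(K,V_{f,\chi})=0.
\end{equation}

For $F=\Q$, Castella and Hsieh \cite{CH} proved \eqref{BK} under the Heegner hypothesis, and Magrone \cite{Ma} allowed the level to have an even number of simple inert prime factors. Both take $p$ good, ordinary and split in $K$. Kobayashi \cite{Ko} extended the method to non-ordinary primes, and Castella and Do \cite{CD} treated the opposite parity at ordinary split primes. Burungale and Sangiovanni Vincentelli \cite{BSV} recently allowed any reduction type at an odd split prime, for characters dominated by the weight of $f$. Over totally real fields, the method of Bertolini and Darmon \cite{BD} gives \eqref{BK} for characters of finite order under hypotheses on the Galois image; see \cite{Ne1,Tam}.

\subsubsection*{Arbitrary infinity types: a second CM field}

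The period that computes $L(f,\chi)$ lives on a quaternionic Shimura variety of dimension $\#\Sigma(\chi)$. Level raising handles dimension $0$, and reciprocity laws for Heegner classes handle dimension $1$. To reach every dimension we introduce a character $\chi'$ of a second CM extension $K'$, with $\Sigma(\chi')$ complementary to $\Sigma(\chi)$. The product $L(f,\chi)L(f,\chi')$ is then a twisted triple product value, computed by a finite sum on a Shimura set. The character $\chi$ occurs in the cohomology of a Shimura surface. Shimura curves with bad reduction at a prime $\ell$ map to this surface, and they yield Galois cohomology classes whose residue at $\ell$ is governed by that sum.

Several ideas are borrowed. The use of Hirzebruch--Zagier cycles and of supersingular curves to bound twisted triple product Selmer groups is due to Y.~Liu \cite{YL}, for elliptic curves over $\Q$. Degenerating a triple product by means of CM forms is the idea of \cite{CD} and, with two CM fields, of Do \cite{Do}. Auxiliary non-vanishing obtained by restricting automorphic forms appears in work of Peng \cite{Pe}. Level raising with bounded error follows Nekov\'a\v r \cite{Ne1}, and passing to a limit over auxiliary primes is in the spirit of Sweeting \cite{Sw}. The $2$-adic argument of \S\ref{twists} is a variant of those of Zhao \cite{Zh} and Kriz--Nordentoft \cite{KN}.

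\subsubsection*{Main results}

Consider the following conditions, none of which involves $p$.
\begin{itemize}
\item[(H1)] The degree $[F:\Q]$ is even.
\item[(H2)] The representation $\pi_v$ is square-integrable at some finite place $v$; if $F=\Q$, we require $v$ not to split in $K$.
\item[(H3)] There is a place $\fq\nmid2$ of $F$, split in $K$ as $\fQ\overline\fQ$ and unramified for $\pi$ and $\chi$, such that $\frac12\bigl(a_\fq-\chi(\fQ)-\chi(\overline\fQ)\bigr)$ is not integral at some place above $2$.
\end{itemize}
The following statement is proved in \S\ref{results}.

\begin{teoA}
Assume that at least one of \emph{(H1)}, \emph{(H2)}, \emph{(H3)} holds. If $L(f,\chi)\neq0$, then
\[
\Sel(K,V_{f,\chi})=0
\]
for every prime $p$ and every $\iota$.
\end{teoA}

Thus $p$ may be $2$, may be inert or ramified in $K$, and may divide the level or the conductor of $\chi$. The form may be non-ordinary, residually reducible or of CM type. We know of no earlier result for general infinity types over a general totally real field.

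In the notation of \cite{Ma}, condition (H2) holds as soon as $N^->1$. So in the quaternionic case we recover \cite[Theorem 1]{Ma} with all its other hypotheses removed. The case $N^-=1$, which is that of \cite{CH}, is covered under (H3).

We fall short of \eqref{BK} only when all three conditions fail. By the \v Cebotarev theorem, the failure of (H3) means that $\tr V\equiv\chi+\chi^{-1}\pmod 2$ on $G_K$ for all the $2$-adic realizations. Hence (H3) holds if some residual representation of $f$ in characteristic $2$ is absolutely irreducible on $G_K$. It also holds if $\chi^4$ is ramified at an odd place where $\pi$ is unramified. In the remaining case, \eqref{BK} would follow from the non-vanishing of a single even quadratic twist of $L(f,\chi)$, which we cannot prove. We do not address the rank $1$ theorem of \cite{Ma}.

The paper is organized as follows. In \S\ref{periods} we construct $\chi'$ and a non-zero period. In \S\ref{shimura} we study the surface, the curves and their special fibres. In \S\ref{classes} we define the cohomology classes and compute their residues. In \S\ref{twists} we use (H3) to find a non-vanishing quadratic twist. In \S\ref{selmer} we prove a reciprocity law and deduce Theorem 1.

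\subsubsection*{Notation}

A hat denotes finite adeles, a subscript $q$ the component above a rational prime $q$, and a superscript $(q)$ the component away from $q$. A bar on a variety denotes base change to $\overline F$. We use $\iota$ to identify complex and $p$-adic embeddings. The coefficient field $E\subset\overline\Q_p$ is a sufficiently large finite extension of $\Q_p$, with integers $\OO$. We put $\OO_n=\OO/p^n$ and $\ord(p)=1$; on $\OO_n$ the valuation is truncated at $n$. Isotypic decompositions are taken over $\overline\Q_p$. A \emph{constant} is independent of the integer $n$ and of the auxiliary prime $\ell$ introduced below, and so is $E$.

\section{Quaternionic modular forms and periods}\label{periods}

\subsection{Galois representations}

The representation $V$ is absolutely irreducible and de Rham above $p$, and its determinant is the cyclotomic character. At every finite place its Weil--Deligne representation corresponds to $\pi_v$ and is pure of weight $-1$ \cite{Ca,Ta,Sa,Sk,Bl}. Put $R=\Ind_K^F\chi$, which is self-dual, and $\bV=R\otimes V$. By Shapiro's lemma $\Sel(K,V_{f,\chi})=H^1_f(F,\bV)$. Purity gives
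\begin{equation}\label{pure}
H^1_f(F_v,\bV)=0\quad(v\nmid p),\qquad H^1_f(F_v,\bV)=H^1_e(F_v,\bV)\quad(v\mid p).
\end{equation}
Let $S_0$ be the set of finite places that divide $p$ or at which $\pi$ or $R$ is ramified.

\subsection{An auxiliary character}

Let $C\supset K$ be a quaternion algebra over $F$ to which $\pi$ has a Jacquet--Langlands transfer $\pi^C$, and let $\sT=K^\times/F^\times$, viewed as a torus over $F$. We use the theorem of Waldspurger \cite{Wa} (see also \cite[\S1.4]{YZZ}) in the following form.
\begin{itemize}
\item[(W)] If the period $\varphi\mapsto\int_{\sT(F)\backslash\sT(\A_F)}\varphi\chi$ is non-zero on $\pi^C$, then $L(f,\chi)\neq0$, and the real places at which $C$ splits are those of $\Sigma(\chi)$. Conversely, if $L(f,\chi)\neq0$, the period is non-zero for some $C$.
\end{itemize}
From here to the end of \S\ref{classes} we assume that $L(f,\chi)\neq0$ and that (H1) or (H2) holds.

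\begin{prop}\label{aux}
There are a CM extension $K'/F$, an anticyclotomic character $\chi'$ of $K'$ and finite places $w,w'\notin S_0$ such that:
\begin{enumerate}
\item $L(f,\chi')\neq0$, and $\Sigma(\chi')$ is the complement of $\Sigma(\chi)$;
\item $w$ ramifies in $K'$, $w'$ splits in $K'$, and $\chi'^2$ is ramified above $w'$;
\item if $F=\Q$, then $K'_v\cong K_v$ for all $v\in S_0$.
\end{enumerate}
\end{prop}

\begin{proof}
If $\#\Sigma(\chi)$ is odd, there is a place $v_0$ as in (H2). Indeed, under (H1) the algebra $C$ of (W) is then ramified at an odd number of real places, hence at a finite place. Let $C'$ be the quaternion algebra ramified exactly at $\Sigma(\chi)$, together with $v_0$ in the odd case. By weak approximation there is a CM extension $K'$, non-split at $v_0$ in the odd case, which satisfies the conditions on $K'$ in (2) and (3). It embeds in $C'$.

By the Kirillov model, $\pi^{C'}$ contains a vector $\varphi\neq0$ on which the units of $K'_{w'}$ act through a character with non-trivial square. As $C'^\times$ is dense in $C'^\times_{w'}$, we have $\varphi(g)\neq0$ for some $g$ with $g_{w'}=1$. The function $t\mapsto\varphi(tg)$ on the compact group $\A_{K'}^\times/K'^\times\A_F^\times$ has a non-zero Fourier coefficient. This gives a character $\chi'$ with a non-zero period on $\pi^{C'}$ and with $\chi'^2$ ramified above $w'$. Now (1) follows from (W).
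\end{proof}

Put $R'=\Ind_{K'}^F\chi'$. By (2) it is irreducible and is not a constituent of $R$.

\subsection{A trilinear period}

Let $M=KK'$ and let $F'$ be the third quadratic extension of $F$ in $M$; it is totally real. Inside the idele class group of $M$, those of $K$ and $K'$ intersect in that of $F$, by Galois descent. They are compact modulo the latter. So there is a unitary Hecke character $\Psi$ of $M$ that restricts to $\chi$ and to $\chi'$. Let $\Pi$ be its automorphic induction to $\GL_2$ over $F'$.

The central character of $\Pi$ is trivial on $\A_F^\times$. At the two places $\tau,\tau'$ above $\sigma$, the representation $\Pi$ is a twist of a discrete series, with weights
\[
\{l_\tau,l_{\tau'}\}=\{|j_\sigma+j'_\sigma|+1,\ |j_\sigma-j'_\sigma|+1\}.
\]
Exactly one of $|j_\sigma|,|j'_\sigma|$ is at least $k_\sigma/2$. Hence $l_\tau,l_{\tau'}\geq2$, so that $\Pi$ is cuspidal, and
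\begin{equation}\label{bal}
|l_\tau-l_{\tau'}|<k_\sigma<l_\tau+l_{\tau'}.
\end{equation}
The Asai parameter of $\Pi$, that is, the tensor induction of $\Ind_M^{F'}\Psi$, is $R\oplus R'$. Indeed, its four natural lines form two Galois orbits. Their stabilizers correspond to $K$ and $K'$, and they act through the transfers of $\Psi$, which are $\chi$ and $\chi'$.

\begin{prop}\label{period}
There is a totally definite quaternion algebra $B$ over $F$ such that, with $B'=B\otimes_FF'$, the integral over $\A_F^\times B^\times\backslash(B\otimes\A_F)^\times$ is non-zero on $\Pi^{B'}\otimes\pi^B$. If $F=\Q$, then $B'$ is ramified at a finite place.
\end{prop}

\begin{proof}
The twisted triple product $L$-function of $(\Pi,\pi)$ has central value $L(f,\chi)L(f,\chi')\neq0$. By Jacquet's conjecture for the cubic algebra $F'\times F$ (\cite[Theorem 1.1]{PS}; see also \cite{Ic}), the integral is non-zero for some quaternion algebra $B$. For weights satisfying \eqref{bal} there is no $\GL_2(\mathbb R)$-invariant trilinear form \cite[\S9]{Pr}, so $B$ is totally definite. If $F=\Q$, then $B$ ramifies at a finite place. That place lies in $S_0$, so it splits in $F'$ by Proposition \ref{aux}(3).
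\end{proof}

\subsection{$p$-adic modular forms}\label{padic}

Put $\rho_0=\bigotimes_\tau\Sym^{l_\tau-2}$. The dual of the archimedean component of $\Pi^{B'}$ has the form $\rho_\infty=\rho_0\otimes(\mu\circ\Nrd)$ for a character $\mu$. It need not be algebraic, because the $l_\tau$ need not all have the same parity. However $l_\tau\equiv l_{\tau'}\pmod2$, and $\mu(x)=\prod_\tau\tau(x)^{1-l_\tau/2}$ for totally positive $x\in F$. Choose a continuous character $\nu$ of $F_p'^\times$ that is given by the same formula on $F_p^\times$ and, through the binomial series, near $1$. Set
\[
W=\rho_0\otimes(\nu\circ\Nrd).
\]
This is a representation of $B_p'^\times/F_p^\times$ with smooth central character. Its restriction to $B_p^\times/F_p^\times$ is algebraic.

\begin{lem}
The character $\varepsilon=\nu/\mu$ of the group $F_+'^\times$ of totally positive elements extends to a smooth character of $\hat F'^\times/\hat F^\times$.
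\end{lem}

\begin{proof}
It is trivial on $F_+^\times$. The central characters of $W$ and $\rho_\infty$ are trivial on a subgroup of finite index of the units, so there is $m\geq1$ with $\varepsilon(u^{2m})=1$ for all units $u$. By Chevalley's theorem there is a Galois-stable compact open subgroup $\mathcal N\subset\hat F'^\times$ such that every global unit in $\mathcal N$ is the $4m$-th power of a unit.

Let $x\in F_+'^\times\cap\hat F^\times\mathcal N$, with conjugate $\bar x$ over $F$. Then $x/\bar x=u^{4m}$ for a unit $u$ with $u\bar u=\pm1$. Hence $x\in F_+^\times u^{2m}$ and $\varepsilon(x)=1$. So $\varepsilon$ is a character of a subgroup of the discrete group $\hat F'^\times/\hat F^\times\mathcal N$, and it extends.
\end{proof}

For a representation $Q$ of $B_p'^\times/F_p^\times$, let $\cA'(Q)$ be the space of functions $\theta:B'^\times\backslash\hat B'^\times/\hat F^\times\to Q$ that are smooth for the action $(h\theta)(g)=h_p\theta(gh)$. The space $\cA'(U',Q)$ of functions fixed by an open subgroup $U'$ makes sense for any $U'_p$-module $Q$. Define $\cA(Q)$ and $\cA(U,Q)$ in the same way for $B$.

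If $\Phi$ is a complex form, with $\Phi(\gamma g)=\rho_\infty(\gamma)\Phi(g)$ for $\gamma\in B'^\times$, then $g\mapsto\varepsilon(\Nrd g)g_p^{-1}\Phi(g)$ lies in $\cA'(W)$. This identifies $\cA'(W)$ with the twist by $\varepsilon\circ\Nrd$ of the space of complex forms. Let $\Pi^\flat\subset\cA'(W)$ be the constituent coming from $\Pi$. The twist is trivial on elements with reduced norm in $\hat F^\times$, in particular on $\hat B^\times$.

By Proposition \ref{period} there are $\theta\in\Pi^\flat$ and $\phi\in\cA(W^\vee)$, the latter generating the finite part of $\pi^B$, such that for small $U$
\begin{equation}\label{I}
\mathcal I=\sum_{x\in B^\times\backslash\hat B^\times/U}\langle\theta(x),\phi(x)\rangle\neq0.
\end{equation}
Choose a place $v_1\nmid p$ where both are spherical. Replace $\theta$ by $(T_{v_1}^2-(q_{v_1}+1)^2)\theta$, where $T_{v_1}$ is the Hecke operator of $B_{v_1}^\times$. This multiplies the period by $a_{v_1}^2-(q_{v_1}+1)^2\neq0$. It also ensures that
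\begin{equation}\label{degzero}
\theta\text{ is killed by every $B_{v_1}^\times$-map from $\Pi^\flat$ to a character $\eta\circ\Nrd$ with $\eta^2=1$.}
\end{equation}

Fix open subgroups $U\subset U'$ of $\hat B^\times$ and $\hat B'^\times$ that fix $\phi$ and $\theta$, each the product of $\hat F^\times$ and a factorizable compact open subgroup. We take them so small at $p$ that the image $\overline U{}'_p$ of $U'_p$ in $B_p'^\times/F_p'^\times$ is torsion-free and $U'_p$ acts on $W$ through $\overline U{}'_p$. Fix a $U'_p$-stable lattice $\Lambda\subset W$, and scale $\theta$ and $\phi$ so that they take values in $\Lambda$ and $\Lambda^\vee$. Finally, let $S$ be a finite set of rational primes containing $2$, $3$ and $p$, outside which $M$, $B$, $\pi$, $\Psi$ are unramified and the compact parts of $U,U'$ are maximal.

\section{Shimura curves and Shimura surfaces}\label{shimura}

\subsection{The surface}

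Fix a real place $\sigma_0$ of $F$. Let $D'$ be the quaternion algebra over $F'$ with $\hat D'=\hat B'$ that is split at the two places above $\sigma_0$ and ramified at the other real places. It is a division algebra, by Proposition \ref{period} when $F=\Q$. Let $Y$ be the canonical model over $F$ of the smooth projective surface
\[
D'^\times\backslash(\C-\mathbb R)^2\times\hat D'^\times/U'.
\]
A $\overline U{}'_p$-module defines a local system on $Y$, denoted by the same letter.

At a place above a prime $q\notin S$, the surface has a smooth projective canonical model. The covers obtained by shrinking the level away from $q$ are finite \'etale over it, and $\hat B'^{(q)\times}$ acts on this tower (\cite{Ki}, \cite[\S3]{TX1}). Our level is small enough for this: the stabilizer in $U'$ of a point of the tower is finite modulo the centre, hence central because $\overline U{}'_p$ is torsion-free.

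\begin{prop}\label{asai}
We have $H^1(\overline Y,W)=0$. In the limit over all levels, the $\Pi^\flat$-isotypic part of $H^2(\overline Y,W(1))$ is $\Pi^\flat\otimes\Theta$, with $\Theta\cong R\oplus R'$ as a $G_F$-module.
\end{prop}

\begin{proof}
The twist of \S\ref{padic} identifies $W$ with the complex local system attached to $\rho_\infty$. The Matsushima--Shimura formula and multiplicity one then give $H^1=H^3=0$ and $\dim\Theta=4$.

\emph{The semisimplification.} By strong multiplicity one, there is a Hecke operator $h$ away from $S$ that projects $H^*(\overline Y,W)$ and $\cA'(U',W)$ onto their $\Pi^\flat$-parts. Let $v$ be a place of $F$ away from $S$ and from the support of $h$. The operator $t_v=q_v^{-1}\prod_{v'\mid v}T_{v'}$ acts on unramified representations by the trace of the Asai parameter. For a continuous representation $Q$ of $\overline U{}'_p$ and a geometric Frobenius $F_v$, put
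\[
\Delta(Q)=\sum_i(-1)^i\tr\bigl(hF_v\mid H^i(\overline Y,Q(1))\bigr)-\tr\bigl(ht_v\mid\cA'(U',Q)\bigr).
\]
On the special fibre at $v$, the Hecke correspondences composed with Frobenius have transversal fixed points. By the Lefschetz formula, $\Delta(Q)$ is therefore a finite sum $\sum n_i\tr(u_i\mid Q)$, with $n_i\in E$ and $u_i\in\overline U{}'_p$ independent of $Q$.

Suppose that $Q$ is a non-trivial irreducible algebraic representation of the adjoint group. Then only $H^2$ is non-zero, and up to semisimplification its Galois action is given by tensor induction (\cite{BL,Re}; see \cite[\S5]{Ne2}). Hence $\Delta(Q)=0$.

The algebraic characters form a basis of the polynomial ring in the class functions $x_\tau=\tau(\Trd^2/\Nrd)$, and $\Delta$ is a finitely supported measure on its spectrum. We have just seen that $\Delta$ is a multiple of the functional $m$ that gives the multiplicity of the trivial character. A finitely supported measure kills a non-zero ideal. The functional $m$ does not, since the form $m(\varphi_1\varphi_2)$ is non-degenerate. So the measure is zero.

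On $\overline U{}'_p$ the character of $W$ is a function of the $x_\tau$: it is a polynomial in their square roots close to $2$. Thus $\Delta(W)=0$, and $\Theta^{\rm ss}\cong R\oplus R'$ by the \v Cebotarev theorem.

\emph{The splitting.} The centre acts on the functions in $\Pi^\flat$ by translation through a finite order character $\omega$ of $\hat F'^\times/F'^\times\hat F^\times$. The locally constant function $\omega\circ\Nrd$ on the tower is defined over $F$, since $G_F$ acts on connected components through $\hat F^\times$. Dividing by it identifies the $\Pi^\flat$-part of $H^2(W(1))$ with the $\Pi^{\flat\vee}$-part of $H^2(W^\vee(1))$, compatibly with $G_F$. Poincar\'e duality now gives $\Theta\cong\Theta^\vee$.

The constituents of $R\oplus R'$ are self-dual and pairwise non-isomorphic. So every simple submodule of $\Theta$ is also a quotient, and is then a direct summand. Hence $\Theta$ is semisimple.
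\end{proof}

\subsection{The curves}

Call a prime $\ell$ of $F$ \emph{good} if it is inert in $F'$ and its norm is a prime number $q\notin S$. For such $\ell$, let $D$ be the quaternion algebra obtained from $B$ by changing the invariants at $\sigma_0$ and $\ell$, and identify $\hat D$ with $\hat B$ away from $\ell$. Let $X$ be the Shimura curve of $D$ whose level is $U$ away from $\ell$ and $F_\ell^\times\OO_{D_\ell}^\times$ at $\ell$. A uniformizer of $D_\ell$ induces an involution $w_\ell$ of $X$.

Since $\ell$ is inert in $F'$, we have $D\otimes_FF'\cong D'$. There is $h\in\hat D'^\times$ which conjugates $\hat D\subset\hat D'$ to the inclusion $\hat B\subset\hat B'$ away from $\ell$, and which conjugates $\OO_{D_\ell}^\times$ into $U'_\ell$. We obtain a finite morphism over $F$
\[
i:X\longrightarrow Y,\qquad[z,g]\longmapsto[(z,z),gh].
\]
It extends to the towers and is equivariant for $\hat B^{(q)\times}\subset\hat B'^{(q)\times}$. The surface $Y$ does not depend on $\ell$.

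\begin{lem}\label{uniform}
Let $Q=W$ or $W^\vee$.
\begin{enumerate}
\item There is a constant $a$ such that $p^a$ kills the torsion of $H^*(\overline X,\Lambda)$ and $H^*(\overline X,\Lambda^\vee)$.
\item At $v\neq\ell$ not above $S$, the space $H^1(\overline X,Q(1))$ is unramified and pure of weight $-1$, and the arithmetic Frobenius satisfies $\Fr_v^2-T_v\Fr_v+q_v=0$.
\item At $v\mid p$ it is semistable over a finite extension of $F_v$ independent of $\ell$, with Hodge--Tate weights in an interval independent of $\ell$.
\end{enumerate}
\end{lem}

\begin{proof}
By strong approximation, the monodromy group of each component of $\overline X$ contains the image of the group $U^1$ of elements of norm one in $U_p$. The torsion of $H^1(\overline X,\Lambda)$ is $H^0(\overline X,W/\Lambda)$ modulo the image of $H^0(\overline X,W)$. On each component it embeds in the finite group $(W/\Lambda)^{U^1}/\mathrm{im}(W^{U^1})$. The same holds for $\Lambda^\vee$, and duality treats $H^2$. This proves (1).

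By \cite{Ca}, $H^1(\overline X,Q(1))$ is a sum of Galois representations attached to Hilbert newforms, which gives (2). The weights of these newforms lie in a fixed finite set. So do their inertial types above $p$, since $U_p$ is fixed. Now (3) follows from \cite{Sa}.
\end{proof}

\subsection{Special fibres}

Let $\ell$ be good. Let $\OO^\ur$ be the strict henselization of $\OO_{F,\ell}$, with residue field $k$, and let $\cY$ be the canonical model of $Y$ at $\ell$. Write $\cS=B^\times\backslash\hat B^\times/U$ and $\cS'=B'^\times\backslash\hat B'^\times/U'$. A subscript $\infty$ denotes the inverse limit over the levels away from $q$. The next two theorems hold compatibly in these towers and equivariantly for the Hecke action away from $q$.

\begin{teor}[\v Cerednik--Drinfeld; {\cite{BZ}, \cite[\S1]{Ne1}}]\label{CDthm}
The curve $X$ has a regular projective model $\cX$ over $\OO_{F,\ell}$, with finite \'etale tower. The geometric special fibre $X_k$ is reduced and nodal, and its components are projective lines indexed by $\cS\sqcup\cS$. The nodes form the Shimura set of Iwahori level at $\ell$, and they join the two copies of $\cS$ according to the correspondence $T_\ell$. The stabilizer of a component of the tower acts on it through a surjection onto $\PGL_2(\mathbb F_q)$. Frobenius and $w_\ell$ induce the same involution of the dual graph, which exchanges the two copies of $\cS$.
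\end{teor}

\begin{teor}[Tian--Xiao; {\cite[\S\S3--7]{TX1}}]\label{TXthm}
The geometric special fibre $Y_k$ contains two smooth divisors $Z_1,Z_2$ with the following properties.
\begin{enumerate}
\item Each $Z_i$ is a disjoint union of projective lines of self-intersection $-2q$, indexed by $\cS'$.
\item The divisors meet transversally. Up to a central translation, the resulting correspondence on $\cS'$ is the Hecke correspondence $T'_\ell$ at the prime of $F'$ above $\ell$.
\item On a finite \'etale cover, the cotangent bundle is a sum $\cK_1\oplus\cK_2$ of line bundles, and numerically $2Z_1=q\cK_2-\cK_1$ and $2Z_2=q\cK_1-\cK_2$.
\end{enumerate}
\end{teor}
The $Z_i$ are the zero loci of the partial Hasse invariants. Part (3) combines this with the Kodaira--Spencer isomorphism on the auxiliary unitary Shimura variety. The intersection matrix given by (1) and (2) is displayed in the introduction of \cite{TX2}.

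\begin{prop}\label{extend}
The morphism $i$ extends to $\cX\to\cY$. After renumbering, it maps each component in the first (resp.\ second) copy of $\cS$ isomorphically onto a component of $Z_1$ (resp.\ $Z_2$). Each of the induced maps $\cS_\infty\to\cS'_\infty$ has the form $[g]\mapsto[zg]$ with $z\in\hat F'^\times$.
\end{prop}

\begin{proof}
\emph{Step 1: every rational curve in $Y_k$ is a component of $Z_1\cup Z_2$.} The normalization $\mathbb P^1$ of such a curve lifts to the cover in Theorem \ref{TXthm}(3). Let $\kappa_i$ be the degree of $\cK_i$ on it. If the curve is not contained in $Z_1\cup Z_2$, then $q\kappa_2\geq\kappa_1$ and $q\kappa_1\geq\kappa_2$, so $\kappa_1,\kappa_2\geq0$. But some $\cK_i$ maps non-trivially to $\Omega^1_{\mathbb P^1}$, which is a contradiction.

\emph{Step 2: a degree count.} Let $N$ be the number of components of $X_k$. Each contains $q+1$ nodes, so $\deg\omega_X=(q-1)N$. The complex uniformization gives $\deg i^*\omega_Y=2(q-1)N$. By adjunction, $\omega_\cY$ has degree $2(q-1)$ on each component of $Z_1\cup Z_2$.

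Resolve the rational map $\cX\dashrightarrow\cY$ over $\OO^\ur$ by blowing up closed points. All components $C$ of the new special fibre are rational. Let $m_C$ be the multiplicity of $C$ and let $d_C$ be its degree over its image, with $d_C=0$ if $C$ is contracted. Step 1 gives
\[
\sum_Cm_Cd_C=N.
\]
Above each point of indeterminacy some exceptional curve is not contracted. So there are at most $N$ such points.

The set of these points is compatible with finite \'etale covers, so its preimage in the tower is Hecke-stable. By weak approximation, the Hecke action is transitive on the nodes and on each copy of $\cS_\infty$. If the set contained a node, it would have at least $(q+1)N/2$ points. If it contained a smooth point, it would have at least $(q^2-q)N/2$ points, because the orbits of $\PGL_2(\mathbb F_q)$ on $\mathbb P^1(k)-\mathbb P^1(\mathbb F_q)$ have at least $q^2-q$ elements. Both numbers exceed $N$, so $i$ extends.

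The degree $d_C$ is invariant under the Hecke action and under Frobenius. Hence it is the same for all $C$, and it equals $1$. By equivariance, all the components in one copy of $\cS$ map to the same $Z_i$.

\emph{Step 3: the maps on components.} Let $m:\cS_\infty\to\cS'_\infty$ be a $\hat B^{(q)\times}$-equivariant map, and write $m([1])=[x]$ with $x\in\hat B'^{(q)\times}$. The group $\Gamma=B^\times\cap U_q$, embedded away from $q$, fixes $[1]$ and hence $[x]$. The subgroup $B'^\times\hat F'^\times$ is closed in $\hat B'^\times$. It follows that $\Ad(x)\Ad(\Gamma)\Ad(x)^{-1}$ consists of $F'$-rational automorphisms of the space $B'^0$ of elements of trace zero.

Since $\Gamma$ is Zariski dense, $\Ad(\Gamma)$ spans $\End_{F'}(B'^0)$. By Skolem--Noether, $\Ad(x)$ is the product of a rational linear map and an adelic scalar. The scalar is rational because $\Ad(x)$ preserves the Lie bracket. So $\Ad(x)=\Ad(\beta)$ with $\beta\in B'^\times$, and $m([1])=[zy]$ with $z$ central and $y\in B_q'^\times$.

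Invariance under $\Gamma$ now says that $\Gamma$ fixes the vertex defined by $y$ in the tree of $\PGL_2$ at each place of $F'$ above $q$. But $\Gamma$ is dense in $U_q$, which fixes only the standard vertex. So we may take $y=1$, and then $m([g])=[zg]$ for all $g$.

Finally, suppose that both copies map to $Z_1$. Since $Z_1$ is a disjoint union of lines, two components with a common neighbour then have the same image. This applies to $[1]$ and $[\mathrm{diag}(q^2,1)_\ell]$, whose images in $\cS'_\infty$ are distinct.
\end{proof}

\section{Hirzebruch--Zagier classes}\label{classes}

\subsection{Construction}

By Proposition \ref{asai} there are a stable lattice $R^\circ\subset R$ and a $G_F$-equivariant map
\[
e:R^\circ\longrightarrow H^2(\overline Y,\Lambda(1))
\]
lifting $r\mapsto\theta\otimes r$. (Start with a map to the torsion-free quotient and multiply by the exponent of the torsion.) In the limit over the levels at $v_1$, the group $B_{v_1}^\times$ acts on $H^2(\overline X,W(1))$ through characters $\eta\circ\Nrd$ with $\eta^2=1$. So \eqref{degzero} shows that $i^*e(r)$ is torsion. Replacing $R^\circ$ by $p^aR^\circ$, we have $i^*e=0$ for every good $\ell$.

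Embed $X$ in $Z=\mathbb P^d\times Y$ by a projective embedding and $i$. There is an exact sequence
\[
H^1(\overline Z,\Lambda(1))\to H^1(\overline X,\Lambda(1))\to H^2_c(\overline Z-\overline X,\Lambda(1))\to H^2(\overline Z,\Lambda(1))\to H^2(\overline X,\Lambda(1)),
\]
whose first term is torsion. Let $H$ be $H^1(\overline X,\Lambda(1))$ modulo torsion. Pulling back along $e$ and pushing out to $H$ gives an extension
\[
0\longrightarrow H\longrightarrow\cE_\ell\longrightarrow R^\circ\longrightarrow0.
\]
Its class $c_\ell\in H^1(F,\Hom(R^\circ,H))$ is the \emph{Hirzebruch--Zagier class} attached to $\ell$.

\begin{prop}\label{local}
The class $c_\ell$ is unramified outside $S$ and $\ell$. For $v\mid p$, the representation $\cE_\ell[1/p]$ is semistable over a finite extension of $F_v$ independent of $\ell$, with Hodge--Tate weights in an interval independent of $\ell$.
\end{prop}

\begin{proof}
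At $v\neq\ell$ not above $S$, the module $Q=\Hom(R^\circ,H)$ is torsion-free, unramified and pure of weight $-1$. The restriction of $c_\ell$ to inertia therefore lies in $Q(-1)^{\Fr_v=1}=0$.

Let $v\mid p$. The local system $i^*W$ comes from an algebraic representation of $D^\times/F^\times$, so its stalks are de Rham \cite[Theorem 1.2]{LZ}. A local system on a geometrically connected smooth variety that is de Rham at one point is de Rham \cite[Theorem 3.9]{LZ}. So $W$ is de Rham on the components of $Y$ that meet $i(X)$, and only these components affect $\cE_\ell$. The compactly supported cohomology of a de Rham local system on a smooth variety is de Rham \cite{LLZ}. Hence $\cE_\ell[1/p]$ is de Rham.

A de Rham extension of semistable representations is semistable \cite[\S6]{Be}. We conclude by Lemma \ref{uniform}(3).
\end{proof}

\subsection{Restriction to the special fibre}

Smooth and proper base change and Proposition \ref{extend} give a Frobenius-equivariant map
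\[
\delta:H^2(\overline Y,\Lambda(1))=H^2(Y_k,\Lambda(1))\longrightarrow H^2(X_k,\Lambda(1))=\cA(U,\Lambda)^2.
\]
Let $\Fr\in G_{F_\ell}$ be an arithmetic Frobenius element. If $\ell$ splits in $K'$, put $\alpha_\ell=\chi'(\Fr)$.

\begin{prop}\label{tate}
There is a constant $a_1$ with the following property. If $\ell$ is good, inert in $K$ and split in $K'$, and if $\alpha_\ell^2\neq1$, then there are $r_0\in R^\circ$ and $u\in\OO^\times$ with
\[
\delta e(r_0)=\bigl(u\,p^{a_1}(\alpha_\ell^2-1)^2\,\theta|_{\hat B^\times},\ 0\bigr).
\]
\end{prop}

\begin{proof}
Identify $H^0(Z_i,\Lambda)$ and $H^2(Z_i,\Lambda(1))$ with $\cA'(U',\Lambda)$. By Theorem \ref{TXthm}, the Gysin maps followed by the restriction maps form the matrix
\[
\begin{pmatrix}-2q&\mathcal T\\ \mathcal T^t&-2q\end{pmatrix},\qquad\text{where }\mathcal T\mathcal T^t=(T'_\ell)^2.
\]
The operator $q^{-1}T'_\ell$ acts on $\Pi^\flat$ by $\tr(\Fr\mid R\oplus R')=\alpha_\ell+\alpha_\ell^{-1}$. So the integral class
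\[
\xi=2q\Gys_1(\theta)+\Gys_2(\mathcal T^t\theta)
\]
restricts to $q^2(\alpha_\ell-\alpha_\ell^{-1})^2\theta$ on $Z_1$ and to $0$ on $Z_2$. Central translations multiply $\theta$ by roots of unity. Proposition \ref{extend} thus gives $\delta\xi=(u(\alpha_\ell^2-1)^2\theta|_{\hat B^\times},0)$ for a unit $u$.

The map $\theta\mapsto\xi$ is equivariant for $\hat B'^{(q)\times}$. By strong multiplicity one and Schur's lemma, $\xi=\theta\otimes y$ rationally, for some $y\in\Theta$. As $\xi$ is integral, $y$ lies in a lattice independent of $\ell$. So $p^{a_1}y=r_0+y'$ with $r_0\in R^\circ$, $y'\in R'$ and $a_1$ constant.

Now $\Fr^2$ is trivial on the torsion-free target of $\delta$, and it does not have the eigenvalue $1$ on $R'$. Hence $\delta(\theta\otimes y')=0$.
\end{proof}

\subsection{The residue at $\ell$}

Let $I\subset G_{F_\ell}$ be the inertia group, and write $X^\ur$ for $X$ over the fraction field of $\OO^\ur$. Put
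\[
\Lambda_n=\Lambda^\vee/p^n,\qquad J=H^1(\overline X,\Lambda_n(1)),\qquad\cA_n=\cA(U,\Lambda_n).
\]
The localization sequence for $X_k\subset\cX_{\OO^\ur}$, together with purity, reads
\begin{equation}\label{loc}
0\to H^1(X_k,\Lambda_n(1))\to H^1(X^\ur,\Lambda_n(1))\xrightarrow{\ \partial\ }\cA_n^2\xrightarrow{\ \mathcal D\ }\cA_n^2,\qquad
\mathcal D=\begin{pmatrix}-q-1&T_\ell\\T_\ell&-q-1\end{pmatrix}.
\end{equation}
Here $\mathcal D$ is the intersection matrix of the components. By Theorem \ref{CDthm}, the operator $\Phi=\Fr\circ w_\ell$ acts trivially on the dual graph of the tower. So it acts trivially on $\cA_n^2$, and by $q$ on the first term of \eqref{loc}, which is the cohomology of the graph twisted by $1$.

For $r\in R^\circ$, the class $e(r)$ extends uniquely to $\cY_{\OO^\ur}$. Let $\tilde e(r)$ be its pull-back to $\cX_{\OO^\ur}$. The restriction of $\tilde e(r)$ to $X^\ur$ vanishes on $\overline X$, so it lies in $H^1(I,H^1(\overline X,\Lambda(1)))$. Up to sign, its image in $H^1(I,H)$ is $c_\ell|_I$ evaluated at $r$; this is the usual comparison between the Hochschild--Serre class and the class of the extension \cite[\S9]{Ja}. For $y\in J^I$, Poincar\'e duality pairs it with $y$ to give
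\[
[r,y]\in H^1(I,\OO_n(1))=\OO_n.
\]

\begin{prop}\label{residue}
If $\tilde y\in H^1(X^\ur,\Lambda_n(1))$ lifts $y\in J^I$, then $[r,y]=\pm\langle\delta e(r),\partial\tilde y\rangle$ with a universal sign. In particular $[r,\Phi y]=[r,y]$ for all $y\in J^I$.
\end{prop}

\begin{proof}
The Hochschild--Serre spectral sequence is multiplicative. So, up to sign, $[r,y]$ is the trace of $\tilde e(r)\cup\tilde y\in H^3(X^\ur,\OO_n(2))$. This trace is the boundary map to $H^4_{X_k}(\cX_{\OO^\ur},\OO_n(2))$ followed by the degree. The boundary map is linear over the cohomology of $\cX_{\OO^\ur}$, so it sends our class to $\tilde e(r)\cup\partial\tilde y$. The degree of this class is $\langle\delta e(r),\partial\tilde y\rangle$.

Every $y\in J^I$ has a lift, because $I$ has $p$-cohomological dimension one. Since $\partial\Phi=\partial$, the last claim follows.
\end{proof}

\section{Quadratic twists}\label{twists}

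This section does not use (H1) or (H2).

\begin{prop}\label{twist}
Assume \emph{(H3)}, $L(f,\chi)\neq0$ and $\Sigma(\chi)\neq\emptyset$. Then there is a non-trivial totally even quadratic character $\eta$ of $F$ with $L(f,\chi\cdot\eta\circ N_{K/F})\neq0$.
\end{prop}

Put $e_\fq=a_\fq-\chi(\fQ)-\chi(\overline\fQ)$. By (H3) there is an isomorphism $\iota_2:\C\cong\overline\Q_2$ such that $\kappa=\ord_2\iota_2(e_\fq)<1$ for some $\fq$. By the \v Cebotarev theorem for the $2$-adic realizations of $f$ and $\chi$, the same valuation occurs for infinitely many split places $\fq$.

By (W), choose $C\supset K$ and $\varphi\in\pi^C$ with non-zero period. We may assume that the archimedean points of $\sT$ act on $\varphi$ through $\chi_\infty^{-1}$. View $C$ as a hermitian plane over $K$ for the reduced norm, with unitary group $\mathrm U$ and adjoint group $C^\times/F^\times$. The torus $\sT$ lifts to $\mathrm U$ by $t\mapsto(t/\bar t,1)$ with respect to the decomposition $C=K\oplus K^\perp$. At a place $\fq$ split in $K$, the group $\mathrm U(F_\fq)$ surjects onto $\PGL_2(F_\fq)$.

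\begin{lem}\label{bounded}
The function $\iota_2\circ\varphi$ is bounded on the image of $\mathrm U(\hat F^{(2)})$.
\end{lem}

\begin{proof}
The decomposition $C=K\oplus K^\perp$ and a CM type define a PEL Shimura variety $\mathrm{Sh}$ with a special point $x_0$, for the group of unitary similitudes with rational multiplier. At each $\sigma\in\Sigma(\chi)$, the form $\varphi$ is a weight vector in a discrete series. Choose the CM type so that it lies in the holomorphic half at all these places.

The pull-back of $\varphi$ is then a nearly holomorphic cusp form: it generates a finite-dimensional algebraic representation of the parabolic subgroup $P$ that stabilizes the Hodge filtration at $x_0$. By the theory of automorphic vector bundles \cite{Ha}, it is a regular function on the $P$-torsor $\mathcal P\to\mathrm{Sh}$ of frames of the de Rham homology of the universal abelian scheme that respect its additional structures.

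For $g\in\mathrm U(\hat F^{(2)})$, let $A_g$ be the fibre at $[x_0,g]$. Then $\varphi(g)$ is the value of this function at $(A_g,b_g)$. Here $b_g$ is the image of a fixed frame $b_1$ of $A_1$ under the natural quasi-isogeny $A_1\to A_g$, which is prime to $2$.

Transport everything by $\iota_2$ and descend to a finite extension of $\Q_2$. Let $\mathcal M$ be the normalization in $\mathrm{Sh}$ of a Siegel moduli scheme of odd level, and let $\mathcal F\to\mathcal M$ be the scheme of all frames of the de Rham homology. Being of CM type, $A_1$ has good reduction over $\overline\Z_2$, and so does every $A_g$. Choose a matrix $\gamma$ such that $b_1\gamma$ is a basis of the integral de Rham homology of $A_1$.

Quasi-isogenies prime to $2$ preserve this lattice. So every $(A_g,b_g\gamma)$ is a $\overline\Z_2$-point of the closure of $\mathcal P\gamma$ in $\mathcal F$. That closure is of finite type, so a regular function on its generic fibre is bounded on its integral points.
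\end{proof}

\begin{proof}[Proof of Proposition \ref{twist}]
Choose a factorizable compact open subgroup $U_\sT\subset\sT(\hat F)$ that fixes $\varphi\chi$, lies in the image of $\hat\OO_K^\times$ and meets $\sT(F)$ trivially. Let $\fn$ be a product of $r$ distinct odd split places $\fq$ with $\ord_2\iota_2(e_\fq)=\kappa$. We take them outside a fixed finite set, so that $\sT(F_\fq)$ is the diagonal torus, $U_{\sT,\fq}=\OO_\fq^\times$ and $\varphi$ is spherical at $\fq$. Put
\[
g_\fn=\prod_{\fq\mid\fn}\begin{pmatrix}\varpi_\fq&1\\0&1\end{pmatrix},\qquad\varphi_\fn(t)=\varphi(tg_\fn)\chi(t).
\]
Let $G_\fn$ be the quotient of $\sT(F)\backslash\sT(\hat F)$ by the elements of $U_\sT$ that are congruent to $1$ modulo $\fn$. It is an extension of $G_1$ by $\prod_{\fq\mid\fn}(\OO_F/\fq)^\times$, and $\varphi_\fn$ is a function on it.

Each class in $G_\fn$ has a representative that is trivial above $2$, and $\iota_2\chi$ takes unit values on such representatives. By Lemma \ref{bounded}, the functions $\iota_2\circ\varphi_\fn$ are bounded independently of $\fn$.

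Of the $q_\fq+1$ cosets in $T_\fq$, two are represented by elements of $\sT(F_\fq)$. The others form the orbit of $g_\fq$ under $\OO_\fq^\times$. Therefore
\[
\sum_{t\in G_\fn}\varphi_\fn(t)=\mathcal J\prod_{\fq\mid\fn}e_\fq,\qquad\text{where }\mathcal J=\sum_{t\in G_1}\varphi_1(t)\neq0.
\]

Let $\Xi$ be the group of totally even characters of $F$ of order at most $2$ that are unramified outside $\fn$. By class field theory $\#\Xi\geq2^{r-[F:\Q]}$. Each $\eta\circ N_{K/F}$ with $\eta\in\Xi$ is a character of $G_\fn$. If the proposition fails, (W) gives $\sum_t\varphi_\fn(t)\eta(N_{K/F}t)=0$ for all $\eta\neq1$ in $\Xi$. Summing over $\Xi$, we get
\[
\mathcal J\prod_{\fq\mid\fn}e_\fq=\#\Xi\cdot\sum_t\varphi_\fn(t),
\]
where $t$ runs over the common kernel of these characters. Taking valuations gives $r\kappa\geq r-O(1)$. Since $\kappa<1$, this is false for large $r$.
\end{proof}

\section{Reciprocity law and Selmer groups}\label{selmer}

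In \S\S\ref{reclaw} and \ref{choice} we return to the assumptions of \S\S\ref{periods}--\ref{classes}. Fix a stable lattice $T\subset V$, with action $\rho$, and put $\bT=R^\circ\otimes T$.

\subsection{Reciprocity law}\label{reclaw}

The following is a version with bounded error of the theorem of Boston, Lenstra and Ribet \cite{BLR}; compare \cite{Ne1}.

\begin{lem}\label{BLR}
There is an integer $a_2$, depending only on $T$, with the following property. Let $Q$ be an $\OO[G_F]$-module killed by $g^2-\tr\rho(g)g+\det\rho(g)$ for all $g\in G_F$, and let $y\in Q$. Then $p^{a_2}y=\jmath_1(t_1)+\jmath_2(t_2)$ for some equivariant maps $\jmath_i:T\to Q$ and some $t_i\in T$.
\end{lem}

\begin{proof}
Extend $g\mapsto\det\rho(g)g^{-1}$ to an anti-involution $\dagger$ of $\OO[G_F]$. The identities below hold on $Q$. The hypothesis says that $x+x^\dagger=\tr\rho(x)$ for all $x$. If $r\in\ker\rho$, then $r^\dagger=-r$ and $(rx)^\dagger=-rx$, so $rx=x^\dagger r$. Computing $rxx'$ in two ways shows that $ur=0$ for every commutator $u=xx'-x'x$. As $u^\dagger=-u$, we have $2u^2=\tr\rho(u^2)$.

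Since $V$ is absolutely irreducible, we can choose $u$ with $\tr\rho(u^2)\neq0$. So a fixed power $p^{a'}$ annihilates $(\ker\rho)Q$, and $x\mapsto p^{a'}xy$ factors through $\rho(\OO[G_F])$. This ring contains $p^{a''}\End(T)$ for a fixed $a''$, and $\End(T)\cong T^2$ as a left module. Take $a_2=a'+a''$.
\end{proof}

Call a good prime $\ell$ \emph{$n$-admissible} if it is inert in $K$ and split in $K'$, if $q+1\equiv a_\ell\equiv0\pmod{p^n}$, and if $\alpha_\ell^2\neq1$. A class in $H^1(F,\bT^\vee(1)/p^n)$ restricts on the inertia group at $\ell$ to a Frobenius-invariant linear form $\bT\to\OO_n$, which we call its \emph{residue}.

\begin{teor}\label{rec}
There is a constant $C_0$ with the following property. For every $n$-admissible $\ell$ and every $\epsilon=\pm1$, there is a $G_F$-map $H\to T^\vee(1)/p^n$ such that the residue $b$ of the image of $c_\ell$ in $H^1(F,\bT^\vee(1)/p^n)$ satisfies
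\[
b(\Fr\,r\otimes t)=b(r\otimes\Fr\,t)=\epsilon\,b(r\otimes t),\qquad\min_{y\in\bT}\ord b(y)\leq C_0+2\ord(\alpha_\ell^2-1).
\]
\end{teor}

\begin{proof}
If $\psi\in\ker\mathcal D$, write $\psi=\partial\tilde\psi$ by \eqref{loc}. The class $(\Phi-q)\tilde\psi$ depends only on $\psi$. So it depends on $\psi$ equivariantly for $w_\ell$ and for the Hecke operators away from $S$ and $q$. Its image under $\partial$ is $(1-q)\psi=2\psi$.

By admissibility, $\psi=(\phi,\epsilon\phi)$ lies in $\ker\mathcal D$. We obtain $x\in J^I$ with $w_\ell x=\epsilon x$ and $T_vx=a_vx$ for almost all $v$. Propositions \ref{tate} and \ref{residue} give
\begin{equation}\label{law}
[r_0,x]=\pm2u\,p^{a_1}(\alpha_\ell^2-1)^2\,\mathcal I\quad\text{in }\OO_n,
\end{equation}
where $\mathcal I\neq0$ is the period \eqref{I}.

By Lemma \ref{uniform}(1), the module $p^{2a}J$ lies in the image of the torsion-free module $p^aH^1(\overline X,\Lambda^\vee(1))$. So the relation of Lemma \ref{uniform}(2) holds on it. By the \v Cebotarev theorem, $Q=\OO[G_F]p^{2a}x$ satisfies the hypothesis of Lemma \ref{BLR}.

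The image of any equivariant map $T\to Q$ lies in $J^I$, since $T$ is unramified at $\ell$. By \eqref{law} and Lemma \ref{BLR}, there are such a map $\jmath$ and $t_0\in T$ with
\[
\ord\,[r_0,\jmath(t_0)]\leq C_0+2\ord(\alpha_\ell^2-1),\qquad C_0=2a+a_1+a_2+\ord(2\mathcal I).
\]

The elements of $p^{2a}J$ pair trivially with the torsion of $H^1(\overline X,\Lambda(1))$. So $\jmath$ induces by duality a map $H\to T^\vee(1)/p^n$, and the corresponding residue is $b(r\otimes t)=\pm[r,\jmath(t)]$.

Since $w_\ell$ commutes with $G_F$, it acts on $Q$ by $\epsilon$. Thus $\Phi\jmath(t)=\epsilon\jmath(\Fr\,t)$, and Proposition \ref{residue} gives $b(r\otimes\Fr\,t)=\epsilon b(r\otimes t)$. The other equality follows because $b$ is Frobenius-invariant.
\end{proof}

\subsection{Choice of the auxiliary primes}\label{choice}

\begin{lem}\label{cheb}
Let $s$ be a cocycle representing a non-zero class in $H^1_f(F,\bV)$. There is $g\in G_{K'}$ that acts on $R$ and $V$ as a complex conjugation and satisfies $\chi'(g)^2\neq1$ and $(1+g)s(g)\neq0$.
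\end{lem}

\begin{proof}
Let $\mathcal G$ be the image of $G_F$ in $\GL(R)\times\GL(V)$, and let $G_0\subset G_F$ be the kernel. The Lie algebra of $\mathcal G$ is reductive and acts semisimply on $\bV$. By purity it has no non-zero invariants. Its cohomology with values in $\bV$ therefore vanishes, and $H^1(\mathcal G,\bV)=0$ (cf.\ \cite{Se}). So $s(G_0)$ spans a non-zero stable subspace $\bV'\subset\bV$.

Let $c$ be a complex conjugation. We claim that $c$ does not act on $\bV'$ by $-1$. We use the fact that a Hodge--Tate character of a number field with a real place has even weight, being a power of the cyclotomic character up to finite order. In particular $\dim\bV'\neq1$.

So if $c=-1$ on $\bV'$, then $\bV'$ is the whole $(-1)$-eigenspace. By semisimplicity the other eigenspace is stable too, and $c$ is central in the image of $G_F$ on $\bV$. Then $\rho(c)$ commutes with each $\rho(g)$ up to sign. The eigenlines of $c$ in $V$ are thus stable under a subgroup of index at most $2$ containing $c$. They have weight $-1$, which contradicts the same fact.

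Hence $(1+c)s(u)\neq0$ for some $u\in G_0$. As $(1+c)s(c)=s(c^2)=0$, the element $g=uc$ satisfies $(1+g)s(g)\neq0$. The inertia groups at $w$ and $w'$ lie in $G_0$, and $s$ vanishes on them. By Proposition \ref{aux}(2), we can multiply $g$ by an element of the first to make it trivial on $K'$. We can then multiply it by an element of the second to ensure that $\chi'(g)^2\neq1$.
\end{proof}

\subsection{Results on Selmer groups}\label{results}

\begin{teor}\label{main}
Assume \emph{(H1)} or \emph{(H2)}. If $L(f,\chi)\neq0$, then $\Sel(K,V_{f,\chi})=0$.
\end{teor}

\begin{proof}
Suppose that a cocycle $s$ represents a non-zero class in $H^1_f(F,\bV)$. After scaling, $s$ takes values in $\bT$. By \eqref{pure} we may also assume that its class is locally trivial at the real places and at the places above $S$ not dividing $p$. It is unramified outside $S$.

Choose $g$ as in Lemma \ref{cheb}. Let $r^\pm$ and $t^\pm$ generate the eigenlines of $g$ in $R^\circ$ and $T$. Since $(1+g)s(g)\neq0$, there is a sign $\epsilon$ such that the operator $P_\epsilon=(1+\epsilon g)\otimes(1+\epsilon g)$ on $\bT$ satisfies
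\[
P_\epsilon s(g)=\lambda\,r^\epsilon\otimes t^\epsilon,\qquad0\neq\lambda\in\OO.
\]

For each large $n$, the \v Cebotarev theorem gives a prime $\ell_n$ of degree one, not above $S$, whose Frobenius agrees with $g$ in a prescribed finite quotient of $G_F$. We take a quotient through which $\mathrm{Gal}(M/F)$ and the reductions modulo $p^n$ of $R^\circ$, $T$, $\chi'$ and $s$ all factor. Then $\ell_n$ is $n$-admissible, and $\ord(\alpha_{\ell_n}^2-1)=\ord(\chi'(g)^2-1)$. Let $z_n\in H^1(F,\bT^\vee(1)/p^n)$ be the class given by Theorem \ref{rec} for $\ell_n$ and $\epsilon$, and let $b_n$ be its residue.

\emph{The local pairing at $\ell_n$.} We have $b_n\circ P_\epsilon=4b_n$, and the image of $P_\epsilon$ lies in $\OO\,r^\epsilon\otimes t^\epsilon$. By Theorem \ref{rec}, $\ord b_n(r^\epsilon\otimes t^\epsilon)$ is therefore bounded independently of $n$. The local Tate pairing is $\langle s,z_n\rangle_{\ell_n}=\pm b_n(s(g))$, and $4b_n(s(g))=\lambda b_n(r^\epsilon\otimes t^\epsilon)$. So
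\begin{equation}\label{upper}
\ord\,\langle s,z_n\rangle_{\ell_n}\text{ is bounded as }n\to\infty.
\end{equation}

\emph{The local pairings above $p$.} The groups $H^1(F_v,\bT^\vee(1)/p^m)$ are finite. After passing to a subsequence, for each $v\mid p$ there is $z_v\in H^1(F_v,\bT^\vee(1))$ such that, for every $m$, we have $z_n\equiv z_v\pmod{p^m}$ locally at $v$ for all large $n$. Let $\cE_v$ be the extension of $R^\circ$ by $T^\vee(1)$ with class $z_v$.

The extension with class $z_n$ is a push-out of $\cE_{\ell_n}$, hence a quotient of $\cE_{\ell_n}\oplus T^\vee(1)$. So each $\cE_v/p^m$ is a quotient of a lattice in a representation that is semistable over a fixed finite extension of $F_v$, with Hodge--Tate weights in a fixed interval (Proposition \ref{local}). By the theorem of T.~Liu \cite{TL}, a $p$-adic representation all of whose finite quotients have this property is itself semistable over that extension.

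Thus the image of $z_v$ lies in $H^1_g(F_v,\bV^\vee(1))$. This space is orthogonal to $H^1_e(F_v,\bV)$ by \cite[Proposition 3.8]{BK}. By \eqref{pure} we get $\langle s,z_v\rangle_v=0$. Hence $\ord\,\langle s,z_n\rangle_v\to\infty$ along the subsequence.

At every other place the local pairing vanishes, either because $s$ is locally trivial or because both classes are unramified. The sum of all the local pairings is zero by global reciprocity. So $\ord\,\langle s,z_n\rangle_{\ell_n}\to\infty$, which contradicts \eqref{upper}.
\end{proof}

\begin{proof}[Proof of Theorem 1]
By Theorem \ref{main}, we may assume that (H3) holds and that (H1) and (H2) fail. Then $\Sigma(\chi)\neq\emptyset$. Otherwise the algebra $C$ of (W) would be totally definite over a field of odd degree, hence ramified at a finite place, and that place would satisfy (H2).

Let $\eta$ be as in Proposition \ref{twist}, and let $F_1$ be the totally real quadratic extension of $F$ that it defines. The base change of $f$ to $F_1$ is cuspidal, because a cusp form that is a discrete series at infinity is not induced from a totally real extension. The base change of $\chi$ to $KF_1$ is anticyclotomic. The central value of this pair is $L(f,\chi)L(f,\chi\cdot\eta\circ N_{K/F})\neq0$, and $F_1$ satisfies (H1). Theorem \ref{main} gives $\Sel(KF_1,V_{f,\chi})=0$. Restriction embeds $\Sel(K,V_{f,\chi})$ in this group.
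\end{proof}

\end{document}
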